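\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\intp}{\int_0^{2\pi}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
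\newcommand{\mob}{\boldsymbol{\mu}}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\begin{large}
\textbf{Global Bifurcation and Limiting Forms of Periodic\\
Capillary-Gravity and Hydroelastic Travelling Waves}
\end{large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Two-dimensional periodic steady waves on deep irrotational water are studied when the surface carries a membrane under tension. Constant tension gives the classical capillary-gravity problem. Computations going back to 1979 indicate that its bifurcating families end in a wave whose surface touches itself and traps a bubble of air. Such waves have been proved to exist only for weak gravity, near Crapper's explicit solution.

It is shown here that, for all values of gravity, surface tension and wavelength, a connected set of symmetric waves joins uniform flow to a smooth wave with a trapped bubble. Resonant (Wilton) bifurcation points are included. The minimal period of the limiting wave is the prescribed wavelength or half of it, unless that wave is itself subharmonically resonant. Moreover, self-contact is the only way in which a connected set of non-trivial waves can become singular: its speeds, lengths and curvatures are bounded, and it stays away from stagnation.

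The proof rests on two estimates. The first bounds the ratio of fluid speed to wave speed from above and below, uniformly in the wave speed. The second shows that a certain integral of a fast wave is almost an integer. The results hold for nonlinear elastic membranes under tension which have neither mass nor bending stiffness. The existence theorem extends to heavy Cosserat membranes when these two quantities are small.
\end{abstract}

\begin{small}
\emph{Keywords:} capillary-gravity waves, hydroelastic waves, free boundary problems, global bifurcation, secondary bifurcations, Wilton ripples, limiting waves, univalent functions.

\emph{2020 Mathematics Subject Classification:} 76B15, 76B45, 35R35, 74F10, 47J15.
\end{small}

\section{Introduction}

Small-amplitude periodic waves beneath a heavy elastic membrane were constructed by Baldi and Toland \cite{BT}. They found primary sheets of solutions and, near double eigenvalues, secondary bifurcations. The prototype of this picture is the theory of Wilton ripples \cite{wilton,TJ,JT}, in which the membrane is replaced by surface tension. Here we ask where the bifurcating families go.

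For pure gravity waves the primary branch leads to a wave of greatest height \cite{T78}. For pure capillary waves Crapper \cite{crapper} found an explicit family, which overhangs and finally touches itself. When both forces act, the computations of Schwartz and Vanden-Broeck \cite{SV} and of Chen and Saffman \cite{CS} show many interconnected families, limited by waves which enclose bubbles. Overhanging and self-touching waves have been obtained rigorously for weak gravity, by perturbing Crapper's solution \cite{AAW,CEG}. Global continua are known in considerable generality \cite{walsh,ASW,WW}, also for hydroelastic waves \cite{AAS}. Those theorems end in lists of alternatives, in which self-intersection appears beside unbounded speed, length or curvature, and the possibility that the branch closes up. To our knowledge, self-contact has not previously been shown to occur for arbitrary gravity and surface tension. This is what we prove.

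\subsection*{Physical Problem}
We use the model of \cite{Theavy,BT}, in a frame moving with the wave speed $c_0$. The fluid has unit density, gravity is $g\geq0$, and lengths are scaled so that the period is $2\pi$. The surface $\mS$ is a curve in the $(x,y)$-plane with arclength $s$, inclination $\vt$, curvature $\kappa=\vt_s$ and length $\ell$ per period.

\textbf{Membrane Elasticity.}
Let $\nu$ be the stretch of the membrane and let $\mu=\nu\kappa$. The stored energy is
\[
E(\nu,\mu)=W(\nu)+\tfrac{\eps}{2}\mu^2,\qquad \eps\geq0 .
\]

\noindent\textbf{H1.} \emph{(Tension)} $W\in C^\infty(0,\infty)$ and $\inf_{\nu\geq1}W'(\nu)>0$. \qed

\smallskip
Let $\rho\geq 0$ be the density of the reference membrane, $d$ its drift velocity and $c=c_0-d$. The balance laws are
\begin{subequations}\label{rod}
\begin{gather}
\nu W'(\nu)-W(\nu)-\tfrac12\rho c^2\nu^2+\tfrac12\eps\mu^2-g\rho y=\text{const},
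\qquad \int_0^\ell\frac{ds}{\nu}=2\pi, \label{rod a}\\
P=\eps\mu_{ss}-\Big(\frac{W'(\nu)}{\nu}-\rho c^2\Big)\mu+\frac{g\rho\cos\vt}{\nu}, \label{rod b}
\end{gather}
\end{subequations}
where $P$ is the pressure beneath the membrane. Until Section \ref{heavy} we suppose that $\eps=\rho=0$. Then \eqref{rod a} is satisfied by the uniform stretch $\ell/2\pi$, and
\begin{equation}\label{tension}
P=-\sigma\kappa,\qquad \sigma=W'(\ell/2\pi).
\end{equation}
Capillary-gravity waves are the case $W(\nu)=\sigma\nu$.

\textbf{Fluid Motion.}
The stream function $\psi$ is harmonic below $\mS$ and zero on $\mS$, and $\nabla\psi\to(0,c_0)$ as $y\to-\infty$. Bernoulli's law gives
\begin{equation}\label{bern}
\tfrac12|\nabla\psi|^2+gy+P=\text{const}\quad\text{on }\mS .
\end{equation}

\subsection{The Free-Boundary Problem}
We seek smooth periodic curves $\mS$, not necessarily graphs, for which these equations hold. A wave is \emph{embedded} if $\mS$ has no double points. It is a \emph{limiting wave} if $\mS$ touches itself and encloses air, while the fluid does not overlap itself. The parameters are
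\[
\lm:=\frac{c_0^2}{\sigma},\qquad \be:=\frac g\sigma .
\]
By H1, $\be$ lies in a fixed interval $[0,\be_0]$. No restriction is placed on $\be_0$.

\subsection{Bifurcation Picture}
The main result, Theorem \ref{thm:main}, says that a connected set of embedded symmetric waves joins the bifurcation point with wave number one to a limiting wave. Since the unit of length is arbitrary, this covers every bifurcation point. There are three steps.

In Section \ref{bounds} we show that the fluid speed lies between $c_0/C$ and $Cc_0$, where $C$ depends only on $\be_0$. The estimate is false for self-intersecting solutions, as Crapper's family shows. Its proof uses the distortion theory of univalent functions.

This leaves the possibility that $\lm\to\infty$ along a branch. No a priori bound can exclude it, because short ripples travel arbitrarily fast. In Section \ref{fast} we find a continuous functional $N$, comparable with $\lm$, whose value on a non-trivial wave is within $C/\lm$ of an integer. A connected set of waves cannot cross the resulting gaps.

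Finally, a branch may meet branches of shorter waves at secondary bifurcation points. To learn only that it leads to some very short limiting wave would say little, since gravity hardly affects such waves. In Section \ref{cont} a count of degrees modulo four shows that the continuation can be made through waves of minimal period $2\pi$ or $\pi$ and through resonant waves, at which the linearized problem has a subharmonic solution. The period $\pi$ is to be expected, since Wilton's ripples of period $2\pi$ merge with waves of period $\pi$.

\begin{remark*}
Mass and bending stiffness are restored in Section \ref{heavy}, but only when they are small, and under H1, whereas the flat membrane in \cite{BT} is unstressed. For strongly stiff or heavy membranes the limiting form remains open; variational existence results are in \cite{Theavy,BTvar}. We do not determine the number of bubbles in a period.
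\qed\end{remark*}

\section{Mathematical formulation}\label{form}
Let $\mX$ be the space of real $2\pi$-periodic $H^1$-functions of $\al$ with zero mean, with norm $\|\cdot\|$. Norms in $L^p(0,2\pi)$ are written $\|\cdot\|_p$. Let $\mC$ be the Hilbert transform, $\mC\cos j\al=\sin j\al$, and let $|D|=\mC\,d/d\al$.

For $\tau\in\mX$ put $\vt=\mC\tau$. Then $\tau-i\vt$ extends holomorphically to
\[
\HH=\{w=\al-it:t>0\},
\]
and tends to zero as $t\to\infty$. Define $z=x+iy$, up to a real constant, by
\begin{equation}\label{z}
z'=e^{-\tau+i\vt},\qquad \intp y\,x'\,d\al=0 .
\end{equation}
Then $z(w)-w$ is periodic and bounded. We take $\mS=z(\R)$ and $\psi\circ z=-c_0t$. The fluid speed is $c_0e^\tau$, and
\[
ds=e^{-\tau}d\al,\qquad \kappa=e^\tau\vt',\qquad \ell=\intp e^{-\tau}d\al\geq2\pi .
\]
Every integer power of $z'$ has mean one, so
\begin{equation}\label{means}
\intp e^{j\tau}\cos j\vt\,d\al=2\pi,\qquad j\in\Z .
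\end{equation}
Equations \eqref{tension} and \eqref{bern} become
$\vt'=\lm\sinh\tau+(\be y-\gamma)e^{-\tau}$ for a constant $\gamma$. On multiplying by $\cos\vt$ and using \eqref{z} and \eqref{means}, we find that $\gamma=0$. Thus the problem is
\begin{equation}\label{eq}
\vt'=\lm\sinh\tau+\be\,y\,e^{-\tau}.
\end{equation}
Equivalently,
\begin{equation}\label{F}
F(\lm,\tau):=\tau-\mK(\lm,\tau)=0,\qquad
\mK(\lm,\tau):=|D|^{-1}\big\{\lm\sinh\tau+(\be y-\gamma)e^{-\tau}\big\},
\end{equation}
where $\be=g/W'(\ell/2\pi)$, and $\gamma=\gamma(\lm,\tau)$ gives the expression in braces zero mean.

The map $\mK:\R\times\mX\to\mX$ is smooth. It is compact, because it takes bounded sets to sets bounded in $H^2$. By iteration, solutions are smooth, and convergence of solutions in $\R\times\mX$ implies convergence of all derivatives. Also $\mK$ is \emph{equivariant}: it commutes with translations and reflections of $\al$. A solution is \emph{trivial} if $\tau=0$, and \emph{symmetric} if some translate of $\tau$ is even.

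We call $(\lm,\tau)$, with $\lm>0$, \emph{embedded} if $z$ is injective on $\R$, and \emph{admissible} if $z$ is injective on the open half-plane $\HH$. The embedded points form an open set $\mO$. Note that $e^{-iz}$ is a holomorphic function of $e^{-iw}$ in the unit disc. Hence embedded points are admissible, by the Darboux--Picard theorem. By Hurwitz's theorem, limits of admissible points are admissible, provided that $\lm$ remains positive.

A \emph{limiting wave} is an admissible solution which is not embedded. For such a wave $\mS$ does not meet the fluid domain $z(\HH)$, by the open mapping theorem. Two arcs through a double point bound disjoint pieces of fluid, so they are tangent and oppositely directed. Since $z$ is locally injective, $\mS$ contains a simple closed loop. The fluid domain is connected and unbounded, so it lies outside this loop. The inside is the trapped bubble.

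\section{The linearized equation}\label{lin}
We have $F(\lm,0)=0$ for all $\lm$. The operator $d_\tau F(\lm,0)$ multiplies $\cos j\al$ and $\sin j\al$ by $(\lm_j-\lm)/j$, where
\begin{equation}\label{lmj}
\lm_j=j+\frac{g}{jW'(1)},\qquad j=1,2,\ldots
\end{equation}
Two of these numbers may coincide, and this is allowed in what follows.

We say that a solution $(\lm,\tau)$ is \emph{short} if there is an integer $n\geq3$ such that $\tau$ and all elements of $\ker d_\tau F(\lm,\tau)\subset\mX$ have period $2\pi/n$. Otherwise it is \emph{long}. Thus a non-trivial long wave has minimal period $2\pi$ or $\pi$, or else it is \emph{resonant}: the linearized equation has a $2\pi$-periodic solution which does not share the wave's minimal period. The point $(\lm_1,0)$ is long, and every long trivial solution is one of the $(\lm_j,0)$. This definition adapts the virtual period of Chow, Mallet-Paret and Yorke \cite{CMY}.

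Let $\Pi_n$ be the orthogonal projection onto the functions of period $2\pi/n$.

\begin{lemma}\label{lemma:short}
A short solution has a neighbourhood in which every zero of $F$, or of any equivariant map sufficiently $C^1$-close to $F$, is short. In particular, the long solutions form a closed set.
\end{lemma}

\begin{proof}
At the given solution, $d_\tau F$ commutes with $\Pi_n$ and is invertible on $\ker\Pi_n$, by the Fredholm alternative. Let $\widetilde F$ be the perturbed map. At nearby points $(I-\Pi_n)d_\tau\widetilde F$, restricted to $\ker\Pi_n$, is close to this invertible operator. Equivariance gives $(I-\Pi_n)\widetilde F(\lm,\Pi_n\tau)=0$. Integrating along the segment from $\Pi_n\tau$ to $\tau$, we see that a nearby zero has $\tau=\Pi_n\tau$. The kernel of the linearization there also lies in the range of $\Pi_n$.
\end{proof}

\section{Bounds for the fluid speed}\label{bounds}
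In this section and the next, $(\lm,\tau)$ is a non-trivial admissible solution of \eqref{eq}, for some number $\be\in[0,\be_0]$. Symmetry is not assumed. Positive constants $C$ depend only on $\be_0$.

Write \eqref{eq} as
\begin{equation}\label{fh}
\vt'=f-h,\qquad f=\tfrac\lm2e^\tau,\qquad h=be^{-\tau},\qquad b=\tfrac\lm2-\be y,
\end{equation}
and put
\[
M=\max_\R f,\qquad K=\max_\R b,\qquad H=\max_\R y-\min_\R y .
\]
Multiplying \eqref{fh} by $e^{-i\vt}$ gives the balance of forces on the surface,
\begin{equation}\label{force}
\frac{\lm}{2z'}=i\big(e^{-i\vt}\big)'+b\,\overline{z'} .
\end{equation}
With $P_t(\al)=t/\pi(t^2+\al^2)$, and writing $\tau(\al,t)$ for the value at $\al-it$,
\begin{equation}\label{poisson}
-\partial_t\tau(\cdot,t)=P_t*\vt',\qquad y(\cdot,t)=-t+P_t*y .
\end{equation}

At a highest point of $\mS$ we have $x'=-\partial_ty\geq1$ and $x'\vt'=y''\leq0$. Hence $h\geq f>0$ there, and so
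\begin{equation}\label{bpos}
b>0\quad\text{on }\R .
\end{equation}
By Green's theorem, $\int yx'\,d\al$ is the signed area of fluid per period, measured from the level $y=0$. It therefore lies between $2\pi\min y$ and $2\pi\max y$. Consequently
\begin{equation}\label{K}
|y|\leq H\ \text{ on }\R,\qquad \tfrac\lm2\leq K\leq\tfrac\lm2+\be_0H .
\end{equation}

\subsection{Consequences of univalence}
We use two classical inequalities \cite[Chapter 1]{pom}. Bieberbach's inequality, for a function $z$ univalent in $\HH$, reads
\begin{equation}\label{bieb}
\big|1+t\,\partial_t\log z'(\al-it)\big|\leq2 .
\end{equation}
Koebe's distortion theorem for a univalent function $\Phi$ in the disc with $\Phi(0)=0$ gives $|\omega\Phi'(\omega)/\Phi(\omega)|\geq(1-|\omega|)/(1+|\omega|)$. Applying it to $e^{-iz}$, and using \eqref{bieb}, we obtain
\begin{equation}\label{koebe}
|\nabla\tau(\al,t)|\leq 3/t,\qquad e^{\tau(\al,t)}\leq\coth(t/2).
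\end{equation}
If $Q\subset\HH$ has horizontal width less than $2\pi$, then $z(Q)$ is disjoint from its translates by multiples of $2\pi$. Hence
\begin{equation}\label{area}
\operatorname{area}z(Q)\leq2\pi\osc_Q y .
\end{equation}

\begin{lemma}\label{lemma:Z}
If $\zeta$ is univalent in $\HH$ and $Z'=1/\zeta'$, then $Z$ is unbounded.
\end{lemma}

\begin{proof}
Let $q(s)=\frac{d}{ds}Z(-ie^s)$ and $u=q'/q$. Inequality \eqref{bieb} for $\zeta$ says that $|2-u|\leq2$, that is, $|u|^2\leq4\re u$. So $|q|$ is non-decreasing.

If $Z$ is bounded, then so is $q$, by Cauchy's estimate, and hence $u\in L^2(0,\infty)$. For each fixed $T$ it follows that $q(s+s')/q(s)\to1$ as $s\to\infty$, uniformly for $s'\in[0,T]$. Therefore
\[
|Z(-ie^{s+T})-Z(-ie^s)|\geq\tfrac12T|q(0)|
\]
for large $s$. Since $T$ is arbitrary, this is a contradiction.
\end{proof}

\begin{lemma}\label{lemma:slow}
There is an absolute constant $\lm_*\in(0,1)$ such that $\lm\geq\lm_*$.
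\end{lemma}

\begin{proof}
Let $t=\min\{1,1/M\}$. Since $\vt'\leq M$, \eqref{poisson} gives $\tau(\al,t)\geq\tau(\al,0)-1$. At a maximum of $\tau$, \eqref{koebe} then yields $2M/\lm\leq3e/t$. Thus $\min\{M,1\}\leq5\lm$.

For small $\lm$ it follows that $M\leq5\lm$ and $e^\tau\leq10$. Moreover
\[
\intp|\vt'|\,d\al\leq\intp(f+h)\,d\al=2\intp f\,d\al\leq20\pi\lm,
\]
so that $|\vt|\leq\pi/8$. By \eqref{means} with $j=\pm2$, $\|e^{|\tau|}\|_2$ is bounded by an absolute constant, and hence $\|y\|_\infty\leq\|y'\|_1\leq C\|\vt\|_2$. Now multiply \eqref{eq} by $y\cos\vt$ to obtain
\[
\intp e^{-\tau}\big(\sin^2\vt+\be y^2\cos\vt\big)\,d\al=-\lm\intp y\sinh\tau\cos\vt\,d\al .
\]
Since $|\sinh\tau|\leq|\tau|e^{|\tau|}$ and $\|\tau\|_2=\|\vt\|_2$, this gives $\|\vt\|_2^2\leq C\lm\|\vt\|_2^2$ with $C$ absolute. That is impossible for small $\lm$.
\end{proof}

\subsection{The upper bound}
\begin{lemma}\label{lemma:upper}
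$\tau\leq C$ and $H\leq C$.
\end{lemma}

\begin{proof}
First we show that
\begin{equation}\label{MK}
M^2\leq C\lm K .
\end{equation}
If not, there is a sequence of solutions with $Kr\to0$, where $r:=\lm/2M^2$. Since $K\geq\lm/2\geq\lm_*/2$, also $r\to0$ and $M\to\infty$. Translate so that $f(0)=M$, and put
\[
\zeta(w)=\frac1r\,z\Big(\frac wM\Big),\qquad Z(w)=\int_0^w\frac{dw}{\zeta'} .
\]
Until \eqref{MK} is proved, we regard $z$, $y$ and $b=\lm/2-\be y$ as functions of the new variable $w$. Since $\log|\zeta'|=\max\tau-\tau$, \eqref{poisson} gives
\[
\log|\zeta'|\geq0,\qquad \log|\zeta'(0)|=0,\qquad \partial_t\log|\zeta'|\leq1 .
\]
In particular $|Z'|\leq1$ and $\log|\zeta'(-i)|\leq1$. By \eqref{force}, for real $\xi_1,\xi_2$,
\begin{equation}\label{Zdiff}
\Big|Z(\xi_2)-Z(\xi_1)-\int_{\xi_1}^{\xi_2}b\,d\bar z\Big|\leq2 .
\end{equation}

Fix $R\geq1$. By Poisson's formula at $-i$, every unit interval in $[-R,R]$ contains a point at which $\log|\zeta'|\leq\pi(1+R^2)$. Call such points good. Given good points $\xi_1<\xi_2$, let $Q$ be the rectangle of depth one beneath $[\xi_1,\xi_2]$, and let $\Gamma$ consist of its other three sides. On $\Gamma$, $|\zeta'|$ is bounded in terms of $R$. On the vertical sides this follows from $\partial_t\log|\zeta'|\leq1$, and on the bottom from \eqref{bieb}. So $z(\Gamma)$ has length $O(r)$, and
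\begin{equation}\label{Gamma}
\osc_\Gamma y\to0,\qquad \int_\Gamma b\,d\bar z\to0,
\end{equation}
uniformly in the choice of good points.

The imaginary part of $b\,d\bar z$ is the exact form $-b\,dy$. Far enough along the sequence, \eqref{Zdiff} and \eqref{Gamma} therefore show that $\im Z$ differs by at most $3$ between good points. As $|Z'|\leq 1$, it differs by at most $5$ between any two points of $[-R,R]$. Using \eqref{Zdiff} again, with \eqref{bpos}, we find that for any two such points
\[
7\geq\Big|\int b\,dy\Big|=\tfrac12(b_1+b_2)|y_1-y_2|\geq\tfrac12\be|y_1-y_2|^2 .
\]
By the maximum principle, $\be\osc_Qy\leq\sqrt{14\be_0}+o(1)$. Green's theorem and \eqref{area} now give
\[
\Big|\int_{\partial Q}b\,d\bar z\Big|=\be\operatorname{area}z(Q)\leq2\pi\sqrt{14\be_0}+o(1).
\]
Combining this with \eqref{Zdiff} and \eqref{Gamma}, we conclude that eventually
\[
|Z|\leq5+2\pi\sqrt{14\be_0}\quad\text{on }[-R,R].
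\]

This bound is independent of $R$. A subsequence of the functions $Z$ converges locally uniformly in $\overline\HH$ to a Lipschitz function $Z_\infty$ which is holomorphic in $\HH$ and bounded on $\R$. By the Phragm\'en--Lindel\"of theorem, $Z_\infty$ is bounded in $\HH$. On the other hand $|Z_\infty'(-i)|\geq1/e$. By Hurwitz's theorem, $Z'_\infty$ has no zeros and a primitive of $1/Z_\infty'$ is univalent. This contradicts Lemma \ref{lemma:Z}, and \eqref{MK} is proved.

In one period the surface passes from its lowest level to its highest and back. Hence
\[
2\pi M\geq\intp f\,d\al=\intp h\,d\al\geq\intp b\,|y'|\,d\al\geq HK .
\]
By \eqref{MK} and \eqref{K}, $H\leq C\sqrt{\lm/K}\leq C$. Then $K\leq C\lm$ and $M\leq C\lm$, which is the bound for $\tau$.
\end{proof}

\subsection{The lower bound}
\begin{theorem}\label{thm:bound}
Every non-trivial admissible solution of \eqref{eq} with $0\leq\be\leq\be_0$ satisfies
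\[
\lm\geq\lm_*,\qquad \|\tau\|_\infty+\|y\|_\infty\leq C,\qquad \|\vt'\|_\infty\leq C\lm,
\]
where $C$ depends only on $\be_0$.
\end{theorem}

\begin{proof}
It remains to bound $L:=\max e^{-\tau}$. Suppose that this maximum is attained at $\al=0$. Put $t_1=\min\{1,1/\lm\}$ and
\[
\varphi(t)=\log L-\int_0^t(P_{t'}*h)(0)\,dt' .
\]
By \eqref{poisson} and Lemma \ref{lemma:upper},
\[
0\leq-\tau(0,t)-\varphi(t)\leq Mt\leq C\quad\text{for } t\leq t_1 .
\]
Hence $\varphi(t_1)\geq-C$. Since $h\leq C\lm L$, also $\varphi(t_1/L)\geq\log L-C$. Now $tP_t(\al)$ increases with $t$ and $h>0$, so $\varphi$ is a concave function of $\log t$. It follows that
\begin{equation}\label{ray}
|z'(-it)|\geq e^{\varphi(t)}\geq\frac{t_1}{Ct},\qquad t_1/L\leq t\leq t_1 .
\end{equation}

By Lemma \ref{lemma:upper} there is $\bar\lm\geq1$, depending on $\be_0$, such that $b\geq\lm/4$ on $\R$ when $\lm\geq\bar\lm$. In that case \eqref{poisson} and \eqref{koebe} give
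\[
\tfrac\lm4\,P_{t_1}*|z'|\leq P_{t_1}*h\leq M+3/t_1\leq C\lm .
\]
The Fej\'er--Riesz inequality \cite[Chapter 3]{duren}, transferred to the half-plane, states that $\int_0^\infty|\Phi(-it)|\,dt\leq\frac12\int_\R|\Phi|\,d\al$ for $\Phi$ in the Hardy space $H^1(\HH)$. With $\Phi=t_1z'/(w-it_1)^2$ it gives
\[
\frac1{t_1}\int_0^{t_1}|z'(-it)|\,dt\leq C .
\]
By \eqref{ray}, $\log L\leq C$.

If $\lm\leq\bar\lm$, then $t_1\geq1/\bar\lm$. Let $Q=\{\al-it:|\al|<t<t_1\}$. In $Q$ we have $|z'(\al-it)|\geq e^{-3}|z'(-it)|$, by \eqref{koebe}. So \eqref{ray} shows that $z(Q)$ has area at least $C^{-1}\log L$. By \eqref{area} and \eqref{poisson} this area is at most $2\pi(H+1)$. Again $L\leq C$.
\end{proof}

\section{Fast waves}\label{fast}
Define
\[
N(\lm,\tau):=\frac{\lm}{4\pi}\intp\big(1+e^{\tau}\big)\,d\al .
\]
By Jensen's inequality $N\geq\lm$, and for admissible solutions $N\leq C\lm$. For Crapper's wave with $k$ crests in a period, a calculation gives $N=k$ at every amplitude.

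We will show that $N$ is almost an integer for every fast wave, without first identifying the wave. The idea of relating an equation such as $|D|\tau=\lm\sinh\tau$ to a complex ordinary differential equation is suggested by work on the Benjamin--Ono and Peierls--Nabarro equations \cite{AT,T97}; see \cite{okamoto} for capillary waves.

\begin{theorem}\label{thm:integer}
There is a constant $C$, depending only on $\be_0$, such that every non-trivial admissible solution of \eqref{eq} with $0\le\be\le\be_0$ satisfies
\[
\operatorname{dist}\big(N(\lm,\tau),\Z\big)\leq C/\lm .
\]
\end{theorem}

\begin{proof}
We may assume that $\lm$ is large. Let $a=\|\tau\|_\infty$, so that $0<a\leq C$. Since $a$ may be arbitrarily small, all errors must be estimated relative to it.

\emph{Step 1: the gravity term.}
Take the coefficient of $e^{ij\al}$, $j\geq1$, in \eqref{force}. That of $1/z'$ is zero, and that of $\overline{z'}$ has modulus $2j|\widehat y(j)|$. Hence
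\[
\lm|\widehat y(j)|\leq\big|(e^{-i\vt}-1)^{\wedge}(j)\big|+\be\big|(y\overline{z'})^{\wedge}(j)\big| .
\]
If $[y]$ is the mean of $y$, then $|[y]|\leq C\|y-[y]\|_2$, by \eqref{z} and Theorem \ref{thm:bound}. So $\lm\|y\|_2\leq C(\|\vt\|_2+\|y\|_2)$, and for large $\lm$
\begin{equation}\label{ysmall}
\|y\|_2\leq Ca/\lm,\qquad \|y\|_\infty\leq\|y'\|_1\leq Ca .
\end{equation}

For the rest of the proof we replace $w$ by the variable $\lm w$, written $\xi-it$, and primes refer to it. The period is now $2\pi\lm$, and
\begin{equation}\label{scaled}
\vt'=\sinh\tau+\eta e^{-\tau},\qquad \eta:=\be y/\lm,\qquad
\sup|\eta|+\int_0^{2\pi\lm}|\eta|\,d\xi\leq\frac{Ca}{\lm} .
\end{equation}
Thus $|\vt'|\leq Ca$, $|\vt|\leq Ca\lm$, and $\eta'=\be\lm^{-2}e^{-\tau}\sin\vt=O(a)$.

The harmonic function $\tau$ is bounded by $a$, and its normal derivative is given by \eqref{scaled}. Local estimates for the Neumann problem bound it on unit half-discs by $Ca$, successively in $C^{0,1/2}$, $C^{1,1/2}$ and $C^{2,1/2}$. Together with interior estimates this gives, for $\Omega:=\tau-i\vt$,
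\begin{equation}\label{Omega}
|\Omega'|\leq\frac{Ca}{1+t},\qquad |\Omega''|\leq\frac{Ca}{(1+t)^2}.
\end{equation}

\emph{Step 2: a linear system.}
Let $U=\frac12\Omega''-\frac14\Omega'^2$, so that $|U|\leq Ca/(1+t)^2$. The Volterra equation
\[
u(w)=1+\int_0^\infty(1-e^{-s})\,U(w-is)\,u(w-is)\,ds
\]
is solved by iteration. Its solution is periodic, holomorphic in $\HH$ and $C^2$ up to $\R$. Differentiating along vertical lines, we find that
\[
u''-iu'+Uu=0,\qquad |u-1|\leq\frac{Ca}{1+t},\qquad |u'|+|u''|\leq Ca .
\]
Put $A=e^{\Omega/2}u$ and $B=e^{-\Omega}(A+2iA')$. These functions are bounded and periodic, and the equation for $u$ becomes
\begin{equation}\label{AB}
A'=\tfrac i2\big(A-e^{\Omega}B\big),\qquad B'=\tfrac i2\big(B-e^{-\Omega}A\big).
\end{equation}
On the real axis define $R=e^{i\vt}A-B$. From \eqref{scaled} and \eqref{AB},
\begin{align}
R'&=\tfrac i2(1+e^\tau)R+i\eta e^{-\Omega}A, \label{R}\\
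A'&=\tfrac i2(1-e^\tau)A+\tfrac i2e^{\Omega}R. \label{A}
\end{align}
Now $R$ is periodic and $\frac12\int_0^{2\pi\lm}(1+e^\tau)\,d\xi=2\pi N$. Integrating \eqref{R} over a period, starting from any point, gives
\[
\big|e^{2\pi iN}-1\big|\,\sup|R|\leq Ca/\lm .
\]
So it suffices to show that $\sup|R|\geq\delta a$ for large $\lm$, with $\delta>0$ depending only on $\be_0$.

\emph{Step 3: $R$ is not small.}
Suppose that $|R|\leq\delta a$, where $\delta$ is small. Let $v$ be the restriction of $|A|^2=e^\tau|u|^2$ to $\R$. Then $|v-1|+|v''|\leq Ca$, and $|v'|\leq C\delta a$ by \eqref{A}. Therefore
\begin{equation}\label{Dv}
\big||D|v(\xi)\big|=\frac1\pi\Big|\int_0^\infty\frac{2v(\xi)-v(\xi+s)-v(\xi-s)}{s^2}\,ds\Big|
\leq Ca\int_0^\infty\frac{\min\{s^2,\delta s,1\}}{s^2}\,ds\leq Ca\sqrt\delta .
\end{equation}
Since $|A|^2$ is bounded and subharmonic,
\begin{equation}\label{sub}
|A(\xi-it)|^2\leq(P_t*v)(\xi).
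\end{equation}
At a fixed large depth $t_0$ we have $|u|\geq\frac12$, so the left side of \eqref{sub} is at least $1/C$. By \eqref{Dv}, $|P_{t_0}*v-v|\leq Ct_0\sqrt\delta$. Hence $v\geq1/2C$ when $\delta$ is small.

Equality holds in \eqref{sub} at $t=0$. Comparing derivatives there, and using \eqref{A}, we obtain
\[
(e^\tau-1)v-\re\big(\bar Ae^\Omega R\big)=-\partial_t|A|^2\big|_{t=0}\geq|D|v .
\]
It follows that $\tau\geq-Ca\sqrt\delta$. By \eqref{scaled}, with $\delta_1=C(\sqrt\delta+1/\lm)$,
\begin{equation}\label{onesided}
\tau\geq-\delta_1a,\qquad \vt'\geq\tau-\delta_1a\quad\text{on }\R .
\end{equation}

When $\delta_1<1$ there is a point $\xi_0$ with $\tau(\xi_0)=a$. By \eqref{Omega}, $\tau\geq a/2$ on an interval of length $1/C$ about it. The first inequality in \eqref{onesided} then gives
\[
\tau(\xi_0,t)+\delta_1a\geq\frac{a}{Ct},\qquad t\geq1 .
\]
The second, with \eqref{poisson}, gives $-\partial_t\tau\geq\tau-\delta_1a$ in $\HH$, whence $\tau(\xi_0,t)\leq ae^{-t}+\delta_1a$. Thus
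\[
\frac1{Ct}\leq e^{-t}+2\delta_1\quad\text{for all }t\geq1 .
\]
This is false for a fixed large $t$ once $\delta$ and $1/\lm$ are small enough.
\end{proof}

Let $\mW$ consist of the non-trivial admissible solutions of \eqref{F}, symmetric or not, together with the points $(\lm_j,0)$. It is closed, by Lemma \ref{lemma:slow} and the implicit function theorem.

\begin{theorem}\label{thm:compact}
There is $n_0$ such that $N\neq n+\frac12$ on $\mW$ for all integers $n\geq n_0$. Every connected subset of $\mW$ has compact closure.
\end{theorem}

\begin{proof}
The first statement follows from Theorem \ref{thm:integer}, from \eqref{lmj}, and from $N\leq C\lm$. The image of a connected set under $N$ is an interval, which must therefore be bounded. So $\lm$ is bounded on the set. By Theorem \ref{thm:bound}, so is $\|\tau\|$. Finally, $\mK$ is compact.
\end{proof}

\section{Continuation through secondary bifurcations}\label{cont}
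The next lemma uses only the general structure of \eqref{F}. It refines Rabinowitz's alternative \cite{rab}, and its proof employs Ize's device of a complementing function \cite{ize}. Related indices for periodic orbits are in \cite{CMY} and, for reversible systems, in \cite{FH}.

\begin{lemma}\label{lemma:global}
Let $\mO'\subset\R\times\mX$ be open and invariant under translations and reflections. Let $F=\tau-\mK$, where $\mK:\mO'\to\mX$ is smooth, compact and equivariant, and $\mK(\lm,0)=0$. Suppose that $d_\tau F(\lm,0)$ acts on $\cos j\al$ as a positive multiple of $\lm_j-\lm$, where $\lm_j\to\infty$ and $(\lm_1,0)\in\mO'$.

Then, in the set of long symmetric solutions in $\mO'$, the component containing $(\lm_1,0)$ is not compact.
\end{lemma}

\begin{proof}
Suppose that it is compact. The set of long symmetric solutions is locally compact, by Lemma \ref{lemma:short}. So it has a compact, relatively open subset $\mA$ which contains the component. Since orbits under translation are connected, $\mA$ is invariant under translations, and hence under reflections.

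Let $\mU$ be a small invariant neighbourhood of $\mA$ whose closure lies in $\mO'$ and contains no other long symmetric solution. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $\mA$ and to $0$ outside $\mU$. By averaging over the group, we may suppose it invariant. Let $\chi_0\in(0,1)$ be a regular value of $\chi(\cdot,0)$, different from all the $\chi(\lm_j,0)$. Define
\[
G(\lm,\tau)=\big(\chi(\lm,\tau)-\chi_0,\ F(\lm,\tau)\big).
\]
Let $X_n\subset\mX$ be the space of even functions of period $2\pi/n$. Increasing $\chi_0$ to $2$ shows that the Leray--Schauder degrees satisfy
\begin{equation}\label{deg0}
\deg\big(G,\ \mU\cap(\R\times X_n)\big)=0\quad\text{for every }n .
\end{equation}

The trivial zeros of $G$ are the endpoints of
\[
J=\{\lm:\chi(\lm,0)>\chi_0\},
\]
a finite union of intervals which contains $\lm_1$. They are non-degenerate, by which we mean that $dG$ is invertible on $\R\times X_1$. The other zeros in $\R\times X_1$ form a compact set of short solutions. By Lemma \ref{lemma:short}, their minimal periods are at most $2\pi/3$, and this remains true after a $C^1$-small equivariant perturbation.

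\emph{Reduction to non-degenerate zeros.}
We perturb $G$ by descending induction on $k$, so that every zero in $\R\times\bigcup_{n\geq k}X_n$ is non-degenerate. This set is closed, so the property survives further small perturbations. It holds for large $k$, when the only such zeros are trivial.

Suppose that it holds for $k+1$. Then the even zeros of minimal period exactly $2\pi/k$ form a compact set. Consider the equivariant maps
\[
(1,0)\quad\text{and}\quad
\Big(0,\ \re\big\{\widehat\tau(j_1)\cdots\widehat\tau(j_p)\,e^{i(j_1+\dots+j_p)\al}\big\}\Big),
\qquad j_1+\dots+j_p\neq0,
\]
where the $j_i$ are non-zero integers. If $\tau$ is even with minimal period $2\pi/k$, the frequencies present in $\tau$ generate $k\Z$. So the values of these maps at $\tau$ span a dense subspace of $\R\times X_k$. By compactness, finitely many of them span the cokernel of $dG|_{\R\times X_k}$ at every zero in question.

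By Sard's theorem we may add a small linear combination of these maps so that $dG|_{\R\times X_k}$ is invertible at all zeros in $\R\times X_k$. These zeros are then finite in number. Next multiply the component $(I-\Pi_k)\mK$ of the current map by $1-s$. This leaves $G$ unchanged on $\R\times X_k$. Since non-zero eigenvalues of a compact operator are isolated, it makes the zeros non-degenerate for small $s\neq0$.

This completes the induction. We may now assume that $G$ has finitely many zeros in $\R\times X_1$, all non-degenerate. The perturbations preserve \eqref{deg0}, and the trivial zeros persist as trivial zeros with the same indices.

\emph{The count.}
Let $\mob$ be the M\"obius function, so that $\sum_{n|j}\mob(n)$ is $1$ for $j=1$ and $0$ for $j>1$. Multiply \eqref{deg0} by $\mob(n)$, sum over $n$ up to a large bound, and reduce modulo $4$, using $(-1)^m\equiv1+2m$.

The index of a trivial zero in $\R\times X_n$ is the sign of $\partial_\lm\chi$ times $(-1)^m$, where $m$ counts the multiples $j$ of $n$ with $\lm_j<\lm$. So the trivial zeros together contribute $2\,\#\{j: n|j,\ \lm_j\in J\}$ to \eqref{deg0}, modulo $4$. Their contribution to the sum is
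\[
2\sum_{\lm_j\in J}\ \sum_{n|j}\mob(n)=2 .
\]

The non-trivial zeros come in pairs $p\neq p^*$. Here $p$ has minimal period $2\pi/k$, with $k\geq3$, and $p^*$ is its translate by $\pi/k$, which is also even. Both lie in $\R\times X_n$ precisely when $n|k$. The index of $p$ there is $(-1)^{m_n(p)}$, where $m_n(p)$ counts the negative eigenvalues of $dG(p)$ on $\R\times X_n$, with algebraic multiplicity.

Let $V$ be the complexified sum of the generalized eigenspaces of $dG(p)$ in $\R\times\mX$ for negative eigenvalues. It splits into subspaces $V_j$, $j\in\Z/k\Z$, on which translation by $2\pi/k$ acts as $e^{2\pi ij/k}$. Reflection exchanges $V_j$ and $V_{-j}$, and $m_n(p)$ is the dimension of the even part of $\bigoplus_{n|j}V_j$. Hence $\sum_{n|k}\mob(n)m_n(p)$ is the dimension of the even part of the sum of those $V_j$ with $j$ coprime to $k$. Since $k\geq3$, no such $j$ equals $-j$. Therefore
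\[
\sum_{n|k}\mob(n)\,m_n(p)=\frac12\sum_{\gcd(j,k)=1}\dim V_j=:e\in\Z .
\]
The same number $e$ is obtained for $p^*$, because the two linearizations are conjugate by a translation. So the pair contributes
\[
\sum_{n|k}\mob(n)\big(2+2m_n(p)+2m_n(p^*)\big)=4e\equiv0 .
\]
We conclude that $0\equiv2$ modulo $4$, a contradiction.
\end{proof}

\section{Limiting waves}\label{limit}
Let $\mB$ be the component containing $(\lm_1,0)$ of the set of long, symmetric, embedded solutions of \eqref{F}.

\begin{theorem}\label{thm:main}
Let $g\geq0$ be arbitrary and suppose that H1 holds; in particular, the tension may be any positive constant. Then:
\begin{itemize}
\item[(i)] The closure $\overline\mB$ is compact in $(0,\infty)\times C^m$ for every $m$. On it the wave speed and the fluid speed are bounded above and away from zero, and the length and curvature of the surface are bounded.
\item[(ii)] The set $\overline\mB\setminus\mB$ is not empty. Each of its points is a smooth symmetric wave whose surface touches itself and encloses a bubble.
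\item[(iii)] Each of these limiting waves has minimal period $2\pi$ or $\pi$, or is resonant in the sense of Section \ref{lin}.
\end{itemize}
\end{theorem}

\begin{proof}
The set $\mB$ is a connected subset of $\mW$, so (i) follows from Theorems \ref{thm:bound} and \ref{thm:compact}. By Lemma \ref{lemma:global} with $\mO'=\mO$, $\mB$ is not compact, and so $\overline\mB\neq\mB$.

A point of $\overline\mB$ is an admissible symmetric solution, and it is long by Lemma \ref{lemma:short}. If it is embedded, then it belongs to the component $\mB$. Hence the points of $\overline\mB\setminus\mB$ are long limiting waves. This proves (ii) and (iii).
\end{proof}

\begin{remark*}
On a closed loop of $\mS$ the derivative $x'$ must take negative values. Therefore $\mB$ contains embedded overhanging waves, whatever the strength of gravity.
\qed\end{remark*}

\begin{remark*}
Restriction to functions of period $2\pi/k$ is equivalent, by scaling, to replacing $g$ by $g/k^2$ and $\lm$ by $\lm/k$. So the theorem holds at every $(\lm_k,0)$, with the periods $2\pi/k$ and $\pi/k$ in (iii). It makes no difference whether $\lm_k=\lm_l$ for another $l$, or whether $l/k$ is an integer. Theorem \ref{thm:compact} applies equally to all secondary branches, including non-symmetric ones.
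\qed\end{remark*}

\section{Heavy membranes with bending stiffness}\label{heavy}
We return to the full system \eqref{rod}, \eqref{bern}, with one more hypothesis.

\smallskip
\noindent\textbf{H2.} \emph{(Convexity)} $W''(\nu)>0$ for $\nu\geq1$. \qed

\begin{theorem}\label{thm:heavy}
Let $g>0$ and $c\in\R$ be given, and suppose that H1 and H2 hold. For all sufficiently small $\eps>0$ and $\rho\geq0$ there is a connected set of embedded symmetric solutions of \eqref{rod}, \eqref{bern} which contains the bifurcation point with wave number one, and whose closure contains a long limiting wave.
\end{theorem}

\begin{proof}
Fix an integer $n\geq\max\{n_0,\lm_1\}$ and let
\[
\mN=\big\{(\lm,\tau):\ \lm>\lm_*/2,\ N(\lm,\tau)<n+\tfrac12,\ \|\tau\|<R_0\big\}.
\]
This set is bounded, open and invariant, and contains $(\lm_1,0)$. By Theorems \ref{thm:bound} and \ref{thm:compact}, we can choose $R_0$ so large that $\partial\mN$ does not meet $\mW$. Since $\mK$ is compact, and $d_\tau F$ is invertible at the two trivial points of $\partial\mN$, there is $\delta>0$ such that
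\begin{equation}\label{gap}
\|F(\lm,\tau)\|\geq\delta\|\tau\|\quad\text{at all admissible points of }\partial\mN .
\end{equation}

Let $(\lm,\tau)$ lie in a fixed bounded neighbourhood of $\overline\mN$. Constants may now depend on it, and on $W$, $g$ and $c$. Put
\[
\bar\nu=\frac{\ell}{2\pi},\qquad \sigma=W'(\bar\nu),\qquad c_0^2=\lm\sigma,\qquad
q=\frac{\lm\sigma}2(e^{2\tau}-1)+gy,
\]
so that $\|q\|_{H^1}\leq C\|\tau\|$. We first treat $\mu$ as an independent continuous periodic function in a fixed ball.

The derivative of the left side of the first equation in \eqref{rod a} with respect to $\nu$ is $\nu(W''(\nu)-\rho c^2)$. By H2 and the implicit function theorem, for small $\eps$ and $\rho$ the two equations in \eqref{rod a} determine $\nu$ near $\bar\nu$. It depends smoothly on $(\mu,\tau)$, has Lipschitz constant $O(\eps)$ in $\mu$, and satisfies
\[
\|\nu-\bar\nu\|_\infty\leq C\big(\eps\|\mu\|_\infty^2+\rho\|\tau\|\big).
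\]

With $\partial_s=e^\tau\partial_\al$, equations \eqref{rod b} and \eqref{bern} can be written
\begin{equation}\label{mu}
\mu=\mR(q+r)+\text{const},\qquad \mR:=\big(\sigma/\bar\nu-\eps\partial_s^2\big)^{-1},
\end{equation}
where
\[
r=\Big(\frac\sigma{\bar\nu}-\frac{W'(\nu)}\nu+\rho c^2\Big)\mu+g\rho\Big(\frac{\cos\vt}\nu-1\Big).
\]
The constant is chosen so that the right side of \eqref{mu} has zero mean with respect to $ds/\nu$. By the maximum principle, $\mR$ has norm at most $\bar\nu/\sigma$ in the supremum norm. Also $r$ is bounded by $C(\eps+\rho)(\|\mu\|_\infty+\|\tau\|)$, and has Lipschitz constant $O(\eps+\rho)$ in $\mu$. So \eqref{mu} is a contraction on a suitable ball, and its solution satisfies $\|\mu\|_\infty\leq C\|\tau\|$.

The remaining equation, $\kappa=\mu/\nu$, is
\[
\tau=\mK_{\eps,\rho}(\lm,\tau):=|D|^{-1}\big(e^{-\tau}\mu/\nu\big).
\]
The map $\mK_{\eps,\rho}$ is smooth and equivariant. For fixed $\eps>0$, $\mu$ is bounded in $H^2$ and $\nu$ in $H^1$, so it is also compact. Fourier series in $s$ give $\|\mR q-\bar\nu q/\sigma\|_2\leq C\sqrt\eps\,\|q\|_{H^1}$. Therefore
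\begin{equation}\label{close}
\|\mK_{\eps,\rho}(\lm,\tau)-\mK(\lm,\tau)\|\leq C\big(\sqrt\eps+\rho\big)\|\tau\| .
\end{equation}

At $\tau=0$, with $\sigma=W'(1)$, the derivative of $\mK_{\eps,\rho}$ multiplies $\cos j\al$ by
\[
\frac{\sigma\lm-\tilde g/j}{j\,(\sigma-\rho c^2+\eps j^2)},\qquad
\tilde g=g-\frac{(g\rho)^2}{W''(1)-\rho c^2}.
\]
Setting this equal to one gives the dispersion relation of \cite{BT}, with tension added. So the hypotheses of Lemma \ref{lemma:global} hold in $\mO\cap\mN$, and the first bifurcation value is close to $\lm_1$.

The component given by that lemma is not compact, but its closure is. Hence its closure contains a long admissible solution outside $\mO\cap\mN$. For small $\eps$ and $\rho$, \eqref{gap} and \eqref{close} exclude non-trivial admissible solutions on $\partial\mN$. By \eqref{close} the two trivial solutions on $\partial\mN$ remain non-degenerate, and so are short. The solution therefore lies in $\mN\setminus\mO$, and is a limiting wave.
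\end{proof}

\end{document}
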